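\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
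\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Localization at a fixed frequency]{Non-perturbative Anderson localization for quasi-periodic block Jacobi operators at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-frequency quasi-periodic block Jacobi operators with analytic blocks and a generic potential. Above a coupling threshold that does not depend on the frequency, we prove Anderson localization for every Brjuno (in particular, every Diophantine) frequency and all phases outside a set of Hausdorff dimension zero. This covers Schr\"odinger operators with an arbitrary non-constant analytic potential, for which the known threshold depended on the frequency. We also strengthen the fixed phase theorem of S.~Klein: the hopping is arbitrary, and the exceptional frequencies have dimension zero.
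\end{abstract}

\maketitle

\section{Introduction and statement}\label{intro}

The simplest of the operators studied here is the quasi-periodic Schr\"odinger operator on $\ell^2(\Z)$,
\begin{equation}\label{schr}
[H\psi]_n=-(\psi_{n+1}+\psi_{n-1})+\la\,V(x+n\om)\,\psi_n .
\end{equation}
It is determined by a real analytic function $V$ on $\T=\R/\Z$, a coupling constant $\la\in\R$, a frequency $\om\in\T$ and a phase $x\in\T$.

To pass to a band of width $l$, let $W,R,F\colon\T\to\mathrm{Mat}_l(\C)$ be real analytic, with $R(x)$ and $F(x)$ Hermitian. Write $W_n=W(x+n\om)$, and likewise for $R$ and $F$. The associated \emph{block Jacobi operator} acts on $\ell^2(\Z,\C^l)$ by
\begin{equation}\label{op}
[H_{\la,\om}(x)\psi]_n=-(W_{n+1}\psi_{n+1}+W_n^*\psi_{n-1}+R_n\psi_n)+\la\,F_n\psi_n .
\end{equation}
It satisfies \emph{Anderson localization} if its spectrum is pure point and its eigenfunctions decay exponentially.

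Put $\chi(x,E)=\det[F(x)-E]$. As in \cite{K}, $F$ has \emph{no constant eigenvalues} if $\chi(\cdot,E)\not\equiv0$ for every $E\in\C$. In that case the set
$$\cT_F=\{t\in\T\colon \spec F(x)\cap\spec F(x+t)\neq\emptyset\ \text{ for all }x\in\T\}$$
is finite, since each of its elements solves $\chi(t,E)=0$ for some $E\in\spec F(0)$. Otherwise $\cT_F=\T$. Note that $0\in\cT_F$.

\begin{definition}
$F$ is \emph{non-degenerate} if $\cT_F=\{0\}$ and $F(x)$ has simple eigenvalues for at least one $x\in\T$.
\end{definition}

For $z\in\C$ let $\norm{z}=\dist(z,\Z)$.

\begin{definition}
Let $\om$ be irrational and let $\cT\subset\T$ be a finite set containing $0$. Denote by $\eta(L)$ the smallest nonzero value of $\norm{k\om-t}$ with $k\in\Z$, $|k|\le L$ and $t\in\cT$. We call $\om$ \emph{$\cT$-Brjuno} if
\begin{equation}\label{brjuno}
\sum_{m\ge0}2^{-m}\log\frac1{\eta(2^m)}<\infty .
\end{equation}
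\end{definition}

For $\cT=\{0\}$ this is the usual \emph{Brjuno} condition, which reads $\sum q_n^{-1}\log q_{n+1}<\infty$ in terms of the continued fraction denominators of $\om$. It holds for all Diophantine numbers and for some Liouville numbers. Throughout, dimension means Hausdorff dimension.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $F$ be non-degenerate. There is $\la_0=\la_0(W,R,F)<\infty$ such that for every $|\la|>\la_0$ and every Brjuno frequency $\om$, the operator $H_{\la,\om}(x)$ satisfies Anderson localization for all $x\in\T$ outside a set of dimension zero.
\end{theorem}

A scalar function is non-degenerate exactly when its minimal period is $1$. If $V$ has minimal period $1/q$, we write $V(x)=V_0(qx)$ and replace $(\om,x)$ by $(q\om,qx)$. This preserves the Brjuno condition, so we obtain the following.

\begin{corollary}
For every non-constant real analytic $V$ there is $\la_0(V)<\infty$ such that for all $|\la|>\la_0(V)$ and all Brjuno $\om$, the operator \eqref{schr} satisfies Anderson localization for all $x$ outside a set of dimension zero.
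\end{corollary}

The second theorem does not require non-degeneracy.

\begin{theorem}\label{thm2}
Let $F$ have no constant eigenvalues. There is $\la_0=\la_0(W,R,F)<\infty$ with the following properties.
\begin{enumerate}[(a)]
\item For every $|\la|>\la_0$ and every $x\in\T$, the operator $H_{\la,\om}(x)$ satisfies Anderson localization for all $\om$ outside a set of dimension zero.
\item For every $\cT_F$-Brjuno frequency $\om$ there is a set $\cL_\om\subset\R$ of dimension zero such that, if $|\la|>\la_0$ and $\la\notin\cL_\om$, then $H_{\la,\om}(x)$ satisfies Anderson localization for all $x$ outside a set of dimension zero.
\end{enumerate}
\end{theorem}

In both theorems the eigenfunctions decay at an exponential rate of at least $\log|\la|-C(W,R,F)$.

\begin{remark}
S.~Klein \cite{K}, extending J.~Bourgain and M.~Goldstein \cite{BG} and J.~Bourgain and S.~Jitomirskaya \cite{BJ}, proved Theorem~\ref{thm2}(a) for \emph{almost every} $\om$, for real blocks with $\det W\not\equiv0$. That result was extended to long-range hopping in \cite{JSY}. R.~Han and W.~Schlag \cite{HS2} obtained it, for invertible $W$, in the regime of non-vanishing Lyapunov exponents and with several frequencies. These theorems discard a null set of frequencies which has no arithmetic description, so they cannot be applied to a given $\om$, such as the golden mean.
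\end{remark}

\begin{remark}
At a fixed Diophantine frequency and for general analytic $V$, L.~H.~Eliasson \cite{E} proved pure point spectrum. Anderson localization was recently proved by H.~Cao, Y.~Shi and Z.~Zhang \cite{CSZ}, who note that their method extends to band operators, and by X.~Li, Z.~Wang, J.~You and Q.~Zhou \cite{LWYZ}; see also \cite{WYZ}. These results are perturbative: the threshold depends on the Diophantine constants of $\om$. (On the other hand, \cite{CSZ,LWYZ} also treat lattices of higher dimension.)

Non-perturbative results at a fixed frequency exist for the almost Mathieu operator \cite{J}, for operators of acceleration one \cite{HS1,GJ}, and for block operators with small acceleration and special symmetries \cite{HS2}. To our knowledge, a threshold independent of $\om$ is new even for \eqref{schr} with general $V$ and Diophantine $\om$. Some arithmetic condition is needed, by Gordon's theorem \cite{Go}.
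\end{remark}

\begin{remark}
Non-degeneracy is an open and dense condition for the uniform norm on a complex strip. Indeed, let $\mu_1,\dots,\mu_l$ be the eigenvalues of $F$, labelled analytically on $\R$. The resultant $\prod_{i,j}(\mu_i(x)-\mu_j(x+t))$ equals $t^lQ(x,t)$, where $Q$ is analytic and depends continuously on $F$. Since $Q(\cdot,0)=\pm\prod_i\mu_i'\prod_{i\ne j}(\mu_i-\mu_j)$, non-degeneracy is the open condition $\min_{|t|\le1/2}\max_x|Q(x,t)|>0$.

For density, first add a small multiple of $\diag(1,\dots,l)$ to make the eigenvalues of $F(0)$ simple. Then add the scalar $g(x)=a\cos2\pi x+b\sin2\pi x$. If $t\in(0,1)$ lies in $\cT_{F+g}$, then $g(x+t)-g(x)\equiv\mu_i(x)-\mu_j(x+t)$ for some $i,j$. Evaluating at $x=0$ and $x=\frac14$ confines $(a,b)$ to $l^2$ analytic curves parametrized by $t$.
\end{remark}

We now describe the proof. Put $\ep=1/\la$ and
$$h(x)=\la^{-1}H_{\la,\om}(x)=\diag(F_n)+\ep\,T(x),$$
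where $T$ is block tridiagonal. For a finite interval $J\subset\Z$, let $h_J$ be the restriction of $h$ to $\ell^2(J,\C^l)$. We work with the Dirichlet determinants
$$f_J(z)=f_J(z;p)=\det[h_J(z)-E],\qquad p=(E,\ep),$$
where $z$, $E$ and $\ep$ are all allowed to be complex. Section~\ref{upper} contains upper bounds and Section~\ref{lower} lower bounds. Localization follows (Section~\ref{loc}) once we exclude double resonances, that is, determinants which are very small at both $z$ and $z+k\om$.

The new step is to exclude them without moving $\om$ (Section~\ref{double}). We measure double resonances by a subharmonic function of the parameter $p$. A weak double resonance at scale $KN$ comes from a strong one at scale $N$. By subharmonicity, the set of strongly resonant parameters is much smaller than the set of weakly resonant ones. This gives an induction which can be started at any large scale from a single non-resonant parameter, and we find such a parameter at a complex energy. Since the starting scale may depend on $\om$, the coupling need not.

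Several tools have earlier sources. The use of circles off the real axis on which the potential dominates is due to E.~Sorets and T.~Spencer \cite{SS}, and for blocks to \cite{DK,K}. Comparing the number of singular phases with the number of zeros of a determinant goes back to \cite{J}, and is used in \cite{HS1,HS2,HSY}. Our subharmonic function is a truncated resultant, and resultants are used to remove resonances in \cite{E,GS2,CSZ}. Exceptional frequency sets of dimension zero appear in \cite{GS2}. The proof of Theorem~\ref{thm2}(a) refines the semi-algebraic argument of \cite{BG}.

The method needs one frequency and large coupling. We do not know whether $\cL_\om$ can be taken empty in Theorem~\ref{thm2}(b).

\section{Upper bounds for Dirichlet matrices}\label{upper}

Let $\T_y=\{z\in\C/\Z\colon|\im z|<y\}$. Fix $0<r\le\frac1{20}$ such that $W,W^*,R,F$ extend from $\T$ to bounded holomorphic functions on $\T_{2r}$. In this section $z,z'\in\T_r$, $|E|,|E'|\le\norm{F}_\infty+1$ and $|\ep|\le1$, and $C$ depends only on $W,R,F$.

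We constantly use the identity $f_J(z+n\om)=f_{J+n}(z)$. The matrices $h_J(z)-E$ are uniformly bounded, so by Cauchy's estimate
\begin{equation}\label{basic}
\begin{gathered}
|f_J(z)|\le C^{|J|},\qquad \norm{\adj(h_J(z)-E)}\le C^{|J|},\\
|f_J(z;E,\ep)-f_J(z';E',\ep)|\le C^{|J|}\bigl(\norm{z-z'}+|E-E'|\bigr).
\end{gathered}
\end{equation}

Part (i) below is the bound on minors of \cite{BJ,K}, with a different proof. Part (ii) takes the place of the avalanche principle of \cite{GS1}.

\begin{proposition}\label{schwarz}
\begin{enumerate}[(i)]
\item The $(n,n')$ block of $\adj(h_J(z)-E)$ has norm at most $C^{|J|}|\ep|^{|n-n'|}$.
\item If the intervals $I$ and $J$ intersect, then
$$|f_{I\cup J}\,f_{I\cap J}-f_I\,f_J|\le C^{|I|+|J|}\,|\ep|^{|I\cap J|}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
The quantities to be estimated are polynomials in $\ep$. By \eqref{basic} and the Schwarz lemma, it suffices to check their order of vanishing at $\ep=0$. By continuity in $E$ we may assume that the blocks of $A=\diag(F_n-E)$ that occur are invertible.

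Since $T$ is block tridiagonal, the Neumann series shows that the $(n,n')$ block of $(A_J+\ep T_J)^{-1}$ is $O(\ep^{|n-n'|})$. This gives (i).

For (ii) we write, for small $\ep$,
$$f_J=\det A_J\cdot\exp\sum_{k\ge1}\frac{(-1)^{k-1}\ep^k}{k}\tr\,(A_J^{-1}T_J)^k .$$
The trace is a sum over the closed walks in $J$ with $k$ steps of size $0$ or $\pm1$, and the weight of a walk does not depend on $J$. A walk in $I\cup J$ which meets both $I\setminus J$ and $J\setminus I$ has more than $|I\cap J|$ steps. Any other walk is counted as many times by the pair $I\cup J$, $I\cap J$ as by the pair $I$, $J$. Also $\det A_{I\cup J}\det A_{I\cap J}=\det A_I\det A_J$. Hence $f_{I\cup J}f_{I\cap J}=f_If_J\,(1+O(\ep^{|I\cap J|}))$.
\end{proof}

\section{Lower bounds on Dirichlet determinants}\label{lower}

\subsection{The setting}\label{setting}

From now on $F$ has no constant eigenvalues. Fix an energy $E_0$ in the compact set $\Sigma_F=\bigcup_{x\in\T}\spec F(x)$. Since $\chi(\cdot,E_0)\not\equiv0$, we can choose $y\in(0,r)$ and $\sigma\in(0,1)$ such that
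$$\chi(z,E)\ne0\quad\text{for }|\im z|=y,\ |E-E_0|\le\sigma .$$
Let $d\ge1$ be the number of zeros of $\chi(\cdot,E_0)$ in $\T_y$. Zeros are always counted with multiplicity.

Constants $C,C',C_1\ge1$ depend only on $W,R,F,E_0,y,\sigma$. We let $K$ be an even integer which is large in terms of these constants. Thus \emph{the constants do not depend on $K$, and neither they nor $K$ depend on $\om$}. Put
$$\kappa=\frac K{30d},\qquad \cP=\{(E,\ep)\in\C^2\colon|E-E_0|<\sigma,\ |\ep|<e^{-K^2}\}.$$
A \emph{scale} is one of the numbers $K,K^2,K^3,\dots$, and the letters $N,M$ always denote scales.

The frequency is assumed to be Brjuno. By \eqref{brjuno}, $\log(1/\eta(L))=o(L)$. Hence $\log q_{n+1}=o(q_n)$, and for large $N$
\begin{equation}\label{sep}
\norm{m\om}>2e^{-\kappa N}\quad\text{for }0<|m|\le8N .
\end{equation}
Up to Lemma~\ref{seed}, a ``large'' scale is one above a threshold which may depend on $\om$, but not on the phase, on $p\in\cP$ or on the other variables in the statements.

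\subsection{Lower bounds along an orbit}

\begin{lemma}\label{factor}
For $p\in\cP$, the function $f_J$ has exactly $d|J|$ zeros $w$ in $\T_y$ and none on $\partial\T_y$. Moreover,
$$|f_J(z)|\ge C^{-|J|}\prod_w\norm{z-w}\qquad\text{for all }z\in\T_y .$$
\end{lemma}

\begin{proof}
The boundary $\partial\T_y$ is invariant under real translations, and $\norm{(F(z)-E)^{-1}}\le C$ on it. As $\ep$ is small, $\norm{(h_J(z)-E)^{-1}}\le2C$ there. So $|f_J|\ge C^{-|J|}$ on $\partial\T_y$, with a new $C$. The number of zeros is therefore constant on $\cP$, and it equals $d|J|$ at $p=(E_0,0)$.

For $z,w\in\overline{\T_y}$ we have $\norm{z-w}\le|e^{2\pi iz}-e^{2\pi iw}|\le4$. The quotient of $f_J(z)$ by $\prod_w(e^{2\pi iz}-e^{2\pi iw})$ has no zeros in $\overline{\T_y}$, and its modulus is at least $(4^dC)^{-|J|}$ on the boundary. The minimum principle finishes the proof.
\end{proof}

\begin{lemma}\label{orbit}
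For every long enough interval $I\subset\Z$ and every $w\in\C$ there is $n_*\in I$ such that
$$\sum_{n\in I\setminus\{n_*\}}\log\frac1{\norm{w-n\om}}\le8|I| .$$
\end{lemma}

\begin{proof}
We may assume that $w$ is real. Let $n_*$ minimize $\norm{w-n\om}$ on $I$, and let $q\le|I|<q'$ be consecutive denominators of $\om$. Recall that $\norm{k\om}\ge\frac1{2q}$ for $0<|k|<q$, and likewise for $q'$.

Split $I$ into at most $2|I|/q$ intervals with at most $q$ elements. In each of them, order the points $n\om$ by their distance to $w$. The $(i+1)$-st point is at distance at least $i/(4q)$. So all points but the first contribute at most $\sum_{i=1}^{q-1}\log(4q/i)\le3q$. The first point, unless it is $n_*\om$, is at distance at least $1/(4q')$. It contributes at most $\log(4q')\le q$ when $I$ is long.
\end{proof}

Write $g_N=f_{[-5N,5N]}$, and let $Z_N=Z_N(p)$ be the multiset of its zeros in $\T_y$. Then $|Z_N|=d(10N+1)\le11dN$. Note that all distances in $\T_y$ are less than $1$.

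\begin{lemma}\label{along}
Let $N$ be large, $p\in\cP$, $z\in\T_y$, and let $I$ be an interval with $|I|\ge N$. There are integers $\nu(n)\ge0$ and reals $X(n)\ge0$ with
$$\sum_{n\in I}\nu(n)\le11dN,\qquad\sum_{n\in I}X(n)\le88dN|I|,$$
such that for all $n\in I$, with the convention $0^0=1$,
$$|g_N(z+n\om)|\ge e^{-CN-X(n)}\,\dist(z+n\om,Z_N)^{\nu(n)} .$$
\end{lemma}

\begin{proof}
Assign each $w\in Z_N$ to the site $n_*$ given by Lemma~\ref{orbit} for $w-z$. Let $\nu(n)$ be the number of zeros assigned to $n$. Let $X(n)$ be the sum of $-\log\norm{z+n\om-w}$ over the other zeros. Now apply Lemmas~\ref{factor} and~\ref{orbit}.
\end{proof}

\subsection{Singular phases}

\begin{definition}
A phase $z\in\T_y$ is \emph{$N$-singular} for $p\in\cP$ if
$$|f_J(z;p)|\le e^{-KN}\quad\text{for all intervals }[-N,N]\subset J\subset[-9N,9N].$$
\end{definition}

\begin{proposition}\label{near}
Let $N$ be large and $p\in\cP$. Suppose that $z\in\T_y$ satisfies
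\begin{equation}\label{weak}
|g_N(z+n\om;p)|\le3e^{-KN}\quad\text{for all }|n|\le4N,
\end{equation}
as is the case when $z$ is $N$-singular. Then $\dist(z+n\om,Z_N)\le e^{-\kappa N}$ for all but at most $N$ of these $n$. In particular, the phases satisfying \eqref{weak} lie in $99dN^2$ closed discs of radius $e^{-\kappa N}$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{along} with $I=[-4N,4N]$. At most $N/2$ sites have $\nu(n)>22d$, and at most $N/2$ have $X(n)>1600dN$. At the other sites,
$$3e^{-KN}\ge e^{-CN}\dist(z+n\om,Z_N)^{22d}.$$
Since $K$ is large, the first claim follows. The discs are centered at the points $w-n\om$ with $w\in Z_N$ and $|n|\le4N$.
\end{proof}

Next we show that a moderately small determinant at one scale forces a singular phase at the previous scale. Define
$$\phi_N(z;p)=\frac1N\log\max\bigl\{|f_J(z;p)|\colon[-3N,3N]\subset J\subset[-4N,4N]\bigr\}.$$

\begin{proposition}\label{conc}
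There is a constant $C_1$, independent of $K$, such that $\phi_N\le C_1$ on $\T_y\times\cP$ and the following holds for large $N$. If $\phi_{KN}(z;p)<-C_1$, then $z+n\om$ is $N$-singular for $p$ for some $|n|\le3KN$.
\end{proposition}

\begin{proof}
The upper bound comes from \eqref{basic}. Assume that no $z+n\om$ with $|n|\le3KN$ is $N$-singular. Apply Lemma~\ref{along} with $I=[-3KN,3KN-1]$. Divide $I$ into $12K$ windows of $N/2$ consecutive sites, numbered from left to right. Call a window \emph{crowded} if $\nu(n)>0$ at more than $N/4$ of its sites. There are at most $44d$ crowded windows.

In the $i$-th window we select a site $n_i$ and an interval $J_i$ with
$$[n_i-N,n_i+N]\subset J_i\subset[n_i-9N,n_i+9N].$$
If the window is crowded, take any $n_i$. As $z+n_i\om$ is not $N$-singular, we can choose $J_i$ with $|f_{J_i}(z)|>e^{-KN}$.

Otherwise, at least $N/4$ sites of the window have $\nu(n)=0$. Let $n_i$ minimize $X$ among them, and put $J_i=[n_i-5N,n_i+5N]$. Then $|f_{J_i}(z)|\ge e^{-CN-X(n_i)}$. The sum of $X(n_i)$ over these windows is at most $\frac4N\sum_{n\in I}X(n)\le CKN$.

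With $a_i=\min\{1,|f_{J_i}(z)|\}$, the two cases together give
\begin{equation}\label{prod}
a_1a_2\cdots a_{12K}\ge e^{-CKN}.
\end{equation}

We now glue the intervals. Since $0<n_{i+1}-n_i<N$, each union $U_m=J_1\cup\dots\cup J_m$ is an interval. Moreover, $N\le|U_m\cap J_{m+1}|\le19N$ and $|U_m|+|J_{m+1}|\le7KN$. By Proposition~\ref{schwarz}(ii) and \eqref{basic},
\begin{equation}\label{glue}
C^{19N}|f_{U_{m+1}}(z)|\ge|f_{U_m}(z)|\,a_{m+1}-C^{7KN}e^{-K^2N}.
\end{equation}
With this value of $C$, we claim that
$$|f_{U_m}(z)|\ge(2C^{19N})^{-m}a_1\cdots a_m\qquad\text{for }1\le m\le12K .$$
This is clear for $m=1$. If it holds for some $m<12K$, then by \eqref{prod} the first term on the right of \eqref{glue} is at least $e^{-C'KN}$. As $K$ is large, the second term is at most half of the first. The claim for $m+1$ follows.

Finally, $U=U_{12K}$ satisfies $[-3KN,3KN]\subset U\subset[-4KN,4KN]$ and $|f_U(z)|\ge e^{-C'KN}$. So $\phi_{KN}(z;p)\ge-C'$, and we take $C_1\ge C'$.
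\end{proof}

\section{An upper bound on the set of double resonances}\label{double}

\subsection{Potential theoretic preliminaries}

Let $D(\xi,s)\subset\C$ denote the open disc of center $\xi$ and radius $s$. For $0<\alpha\le1$, let $\cH^\alpha(G)$ be the infimum of $\sum s_i^\alpha$ over all countable covers of $G$ by discs of radii $s_i$. This set function is countably subadditive, and $\cH^1(D(\xi,s))=s$. If $\sum_n\cH^\alpha(G_n)<\infty$ for every $\alpha$, then $\limsup G_n$ has dimension zero.

The next lemma is a form of Cartan's estimate, in the spirit of the splitting lemma of \cite{BGS}.

\begin{lemma}\label{cartan}
Let $v\le0$ be continuous and subharmonic on $D(0,10)$, let $0<\rho\le\frac14$ and $B\ge1$. Let $G\subset D(0,1)$. Suppose that $v\le-4B$ on $G$, and that each point of $G$ is within distance $\rho$ of a point where $v\ge-1$. Then
$$\cH^\alpha(G)\le\frac{20}\alpha\,(2\rho)^{\alpha B}\qquad\text{for }0<\alpha\le1 .$$
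\end{lemma}

\begin{proof}
Let $\mu=\frac1{2\pi}\Delta v$. Fix $\xi\in G$ and let $m(s)\le0$ be the mean of $v$ on $\partial D(\xi,s)$. It is a nondecreasing convex function of $\log s$.

The normalized Poisson kernel of $D(\xi,2\rho)$ is at least $\frac13$ at points within $\rho$ of $\xi$. As $v\le0$, we get $-1\le\frac13m(2\rho)$. Put $s_0=(2\rho)^B$. Convexity on $[s_0,1]$ gives $m(2\rho)\le m(s_0)/B$, so $m(s_0)\ge-3B$. By Jensen's formula,
$$\int_0^{s_0}\mu(D(\xi,s))\,\frac{ds}s=m(s_0)-v(\xi)\ge1 .$$
Hence there is $s_\xi\in(0,s_0]$ with $\mu(D(\xi,s_\xi))\ge\alpha(s_\xi/s_0)^\alpha$. Jensen's formula also gives
$$\mu(D(0,2))\le\mu(D(\xi,3))\le\frac{m(8)-m(3)}{\log(8/3)}\le4 .$$
By Vitali's lemma there are disjoint discs $D(\xi_i,s_{\xi_i})\subset D(0,2)$ whose fivefold enlargements cover $G$. For them, $\sum(5s_{\xi_i})^\alpha\le5\alpha^{-1}s_0^\alpha\,\mu(D(0,2))$.
\end{proof}

\subsection{The induction on scales}

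\begin{definition}
A parameter $p\in\cP$ has an \emph{$(N,k)$-resonance} if there is $z\in\T_y$ such that $z$ and $z+k\om$ are both $N$-singular for $p$. We denote by $\cD_N(k,L)$ the set of $p\in\cP$ which have an $(N,k')$-resonance for some integer $k'$ with $|k'-k|\le L$.
\end{definition}

For $k\in\Z$ and $p\in\cP$ define
$$u_{N,k}(p)=\frac1{|Z_N|}\sum_{w\in Z_N(p)}\max\bigl\{\phi_N(w;p),\ \phi_N(w+k\om;p),\ -K\bigr\},$$
and put
$$v_{N,k}=\frac{u_{N,k}-C_1}{2C_1}\le0,\qquad B=\frac\kappa{100\,d\,C_1}.$$
Since $B$ is proportional to $K$, we may assume that
\begin{equation}\label{Bbig}
B\ge4\quad\text{and}\quad10^4K\le2^{B/2}.
\end{equation}

\begin{lemma}\label{vprop}
Let $N$ be large and $k\in\Z$.
\begin{enumerate}[(i)]
\item If $p\colon D(0,10)\to\cP$ is holomorphic, then $v_{N,k}(p(\xi))$ is continuous and subharmonic in $\xi$.
\item If $p\in\cD_N(k,N)$, then $v_{N,k}(p)\le-4B$.
\item If $p\in\cP\setminus\cD_N(k,6KN)$, then $v_{KN,k}(p)\ge-1$.
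\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{factor} and the residue theorem, the monic polynomial with roots $e^{2\pi iw}$, $w\in Z_N(p(\xi))$, has holomorphic coefficients. So the multiset of zeros depends continuously on $\xi$. Off a discrete set of $\xi$, the zeros are locally given by holomorphic functions.

The maximum in the definition of $u_{N,k}$ is a continuous plurisubharmonic function of $(w,p)$. Hence $u_{N,k}(p(\xi))$ is continuous, and it is subharmonic off a discrete set. Such a set is removable.

(ii) Let $z$ and $z+k'\om$ be $N$-singular, with $|k-k'|\le N$. By Proposition~\ref{near}, for at least $N$ sites $n\in[-N,N]$ there is $w_n\in Z_N$ with $\norm{w_n-z-n\om}\le e^{-\kappa N}$. These zeros are distinct, by \eqref{sep}.

Let $[-3N,3N]\subset J\subset[-4N,4N]$. Both $J+n$ and $J+n+k-k'$ contain $[-N,N]$ and lie in $[-9N,9N]$. By \eqref{basic},
\begin{align*}
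|f_J(w_n)|&\le|f_{J+n}(z)|+C^Ne^{-\kappa N},\\
|f_J(w_n+k\om)|&\le|f_{J+n+k-k'}(z+k'\om)|+C^Ne^{-\kappa N}.
\end{align*}
The determinants on the right are at most $e^{-KN}$. So the term of $u_{N,k}$ corresponding to $w_n$ is at most $C-\kappa$. All the other terms are at most $C_1$, and $|Z_N|\le11dN$. Therefore
$$v_{N,k}(p)\le-\frac{\kappa-C}{22\,d\,C_1}\le-4B .$$

(iii) Suppose that $v_{KN,k}(p)<-1$, that is, $u_{KN,k}(p)<-C_1$. Then for some $w\in\T_y$ both $\phi_{KN}(w;p)$ and $\phi_{KN}(w+k\om;p)$ are less than $-C_1$. By Proposition~\ref{conc}, $w+n\om$ and $w+(k+n')\om$ are $N$-singular for some $|n|,|n'|\le3KN$. Thus $p\in\cD_N(k,6KN)$.
\end{proof}

The following proposition is the core of the paper.

\begin{proposition}\label{propagate}
Let $p\colon D(0,10)\to\cP$ be holomorphic. Let $M$ be large, $N=K^jM$ with $j\ge1$, and $k\in\Z$. Suppose that
$$p(\xi_*)\notin\cD_M(k,7N)\quad\text{for some }\xi_*\in D(0,\tfrac18).$$
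Then for $0<\alpha\le1$,
$$\cH^\alpha\bigl\{\xi\in D(0,\tfrac1{16})\colon p(\xi)\in\cD_N(k,N)\bigr\}\le\frac{20}\alpha\,2^{-\alpha2^j}.$$
\end{proposition}

\begin{proof}
We view the sets $\cD_N(k,L)$ and the functions $v_{N,k}$ in the variable $\xi$. Put
$$\delta_1=2^{-B},\quad\delta_{j+1}=\delta_j^2,\qquad r_1=\tfrac18,\quad r_{j+1}=r_j-300K\delta_j .$$
By \eqref{Bbig}, $\delta_j\le2^{-2^j}$ and $r_j>\frac1{16}$. Keeping $M$ and $\xi_*$ fixed, we prove by induction on $j$ that for every $k$ with $\xi_*\notin\cD_M(k,7N)$,
\begin{equation}\label{ind}
\cH^\alpha\bigl(\cD_N(k,N)\cap D(0,r_j)\bigr)\le\frac{20}\alpha\,\delta_j^\alpha\qquad\text{for }0<\alpha\le1 .
\end{equation}

For $j=1$, Lemma~\ref{vprop}(iii) gives $v_{N,k}(\xi_*)\ge-1$. Then \eqref{ind} follows from Lemma~\ref{vprop}(ii) and Lemma~\ref{cartan} with $\rho=\frac14$.

Assume the claim for $N=K^jM$, and let $\xi_*\notin\cD_M(k,7KN)$. For $|i|\le6K$ we have $\cD_M(k+iN,7N)\subset\cD_M(k,7KN)$. So \eqref{ind} holds for each $k+iN$. Summing over $i$ with $\alpha=1$,
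$$\cH^1\bigl(\cD_N(k,6KN)\cap D(0,r_j)\bigr)\le260K\delta_j .$$
Let $\rho=300K\delta_j$ and $\xi\in D(0,r_{j+1})$. The disc $D(\xi,\rho)$ lies in $D(0,r_j)$, and it is too large to be contained in $\cD_N(k,6KN)$. By Lemma~\ref{vprop}(iii), it contains a point where $v_{KN,k}\ge-1$. Lemma~\ref{vprop}(ii) and Lemma~\ref{cartan} now give
$$\cH^\alpha\bigl(\cD_{KN}(k,KN)\cap D(0,r_{j+1})\bigr)\le\frac{20}\alpha\,(600K\delta_j)^{\alpha B}.$$
By \eqref{Bbig}, $(600K\delta_j)^B\le\delta_j^{B/2}\le\delta_{j+1}$. This completes the induction.
\end{proof}

\subsection{A parameter without double resonances}

\begin{lemma}\label{Estar}
There is $E_*\in D(E_0,\sigma/80)$ such that any two zeros of $\chi(\cdot,E_*)$ in $\T_y$ with the same imaginary part differ by an element of $\cT_F$. If $F$ is non-degenerate, these zeros are also simple.
\end{lemma}

\begin{proof}
Choose a small disc in $D(E_0,\sigma/80)$ on which the number of distinct zeros of $\chi(\cdot,E)$ in $\T_y$ is maximal. There the zeros are holomorphic functions $z_i(E)$ of constant multiplicity. They are not constant, since $\chi(z,\cdot)\not\equiv0$, so they are open maps.

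Each harmonic function $\im(z_{i'}-z_i)$ either vanishes identically or has a nowhere dense zero set. Take $E_*$ outside these nowhere dense sets. If $\im z_{i'}(E_*)=\im z_i(E_*)$, then $z_{i'}-z_i$ is a real constant $t$. The resultant of the polynomials $\chi(z,\cdot)$ and $\chi(z+t,\cdot)$ then vanishes on the open image of $z_i$, hence for all $z$. So $t\in\cT_F$.

Suppose that $z_i$ is a multiple zero. Differentiating $\chi(z_i(E),E)=0$ gives $\partial_E\chi(z_i(E),E)=0$. So the discriminant of $\chi(z,\cdot)$ vanishes on an open set, hence for all $z$. This is impossible for non-degenerate $F$.
\end{proof}

\begin{lemma}\label{seed}
There is $0<\ep_*<e^{-K^2}/160$, independent of $\om$, with the following property. Suppose that $\ep=0$, or that $F$ is non-degenerate and $|\ep|<\ep_*$. If $M$ is large and $(E_*,\ep)$ has an $(M,k)$-resonance, then
$$\norm{(k+m)\om-t}\le2e^{-\kappa M}\quad\text{for some }|m|\le18M\text{ and }t\in\cT_F .$$
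\end{lemma}

\begin{proof}
Let $z_1,\dots,z_d$ be the zeros of $\chi(\cdot,E_*)$ in $\T_y$, and let $z$ and $z+k\om$ be $M$-singular.

If $\ep=0$, then $Z_M$ consists of the points $z_i-n\om$ with $|n|\le5M$. By Proposition~\ref{near} there are $|n|,|n'|\le9M$ and $i,i'$ with
$$\norm{z+n\om-z_i}\le e^{-\kappa M},\qquad\norm{z+(k+n')\om-z_{i'}}\le e^{-\kappa M}.$$
For large $M$ this forces $\im z_i=\im z_{i'}$. Take $t=z_{i'}-z_i$ and $m=n'-n$.

Now let $F$ be non-degenerate. Then the $z_i$ are simple and have distinct imaginary parts. Choose $\gamma>0$ so that the closed strips $S_i=\{w\colon|\im(w-z_i)|\le\gamma\}$ are disjoint and lie in $\T_y$. The matrix $F-E_*$ is invertible on their boundaries. As in Lemma~\ref{factor}, there is $\ep_*$, independent of $\om$ and $M$, such that for $|\ep|<\ep_*$ each $S_i$ contains exactly $10M+1$ zeros of $g_M$. This accounts for all of $Z_M$.

Consider the two families of points $z+n\om$ and $z+(k+n')\om$, where $|n|,|n'|\le4M$. By Proposition~\ref{near}, at least $7M+1$ members of each family are within $e^{-\kappa M}$ of a zero of $g_M$. All these points have the same imaginary part. So for large $M$ the zeros in question lie in a single strip $S_i$.

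Since $14M+2>10M+1$, two members are close to the same zero. By \eqref{sep} they belong to different families. Take $t=0$ and $m=n'-n$.
\end{proof}

\subsection{Elimination of double resonances}

\begin{proposition}\label{elim}
Let $\om$ be $\cT_F$-Brjuno. There is a set $\cL\subset\C$ of dimension zero, empty if $F$ is non-degenerate, with the following property. For each $\ep\in D(0,\ep_*)\setminus\cL$ there is a set $\cE\subset D(E_0,\sigma/160)$ of dimension zero such that, if $E\in D(E_0,\sigma/160)\setminus\cE$, then for all but finitely many scales $N$,
$$(E,\ep)\text{ has no $(N,k)$-resonance with }20N\le|k|\le20KN .$$
\end{proposition}

\begin{proof}
Let $\eta$ be defined with $\cT=\cT_F$, and put
$$b(N)=\max\bigl\{\sqrt N,\ \log(1/\eta(30KN))\bigr\}.$$
By \eqref{brjuno}, the sum of $b(N)/N$ over all scales is finite. Let $j=j(N)$ be the largest integer with $K^{-2j}N\ge b(N)$. Then $K^{-2j}\le K^2b(N)/N$, so
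\begin{equation}\label{sumj}
\sum_NK^{-2j(N)}<\infty .
\end{equation}
In particular $j\to\infty$. We discard finitely many $N$ whenever convenient. Put $M=K^{-2j}N$ and $M'=K^{-j}N$. These scales tend to infinity with $N$. For $0\le s\le14$ let
$$\Lambda_s=\{k\in\Z\colon(20-s)N\le|k|\le(20K+s)N\}.$$

If $k\in\Lambda_{14}$ and $|m|\le18M'$, then $N\le|k+m|\le30KN$. As $\cT_F$ is finite, $(k+m)\om\notin\cT_F$ when $N$ is large. Hence for all $t\in\cT_F$,
\begin{equation}\label{far}
\norm{(k+m)\om-t}\ge\eta(30KN)\ge e^{-M}>2e^{-\kappa M}\ge2e^{-\kappa M'}.
\end{equation}

\emph{Step 1: the coupling.} Let $\cL_N$ be the set of $\ep\in D(0,\ep_*)$ such that $(E_*,\ep)$ has an $(M',k)$-resonance with $k\in\Lambda_7$. Put $\cL=\limsup\cL_N$. If $F$ is non-degenerate, then $\cL=\emptyset$ by Lemma~\ref{seed} and \eqref{far}.

In general, Lemma~\ref{seed} and \eqref{far} show that $(E_*,0)$ has no $(M,k)$-resonance with $k\in\Lambda_{14}$. Apply Proposition~\ref{propagate} to $p(\xi)=(E_*,e^{-K^2}\xi/10)$, with $\xi_*=0$, with the scales $M$ and $M'=K^jM$, and with each multiple $k$ of $M'$ in $\Lambda_7$. There are at most $50K^{j+1}$ such $k$, and the intervals $[k-M',k+M']$ cover $\Lambda_7$. So
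$$\cH^\alpha(\cL_N)\le50K^{j+1}\cdot\frac{20}\alpha\,2^{-\alpha2^j}=O_{\alpha,K}(K^{-2j}).$$
By \eqref{sumj}, $\cL$ has dimension zero.

\emph{Step 2: the energy.} Fix $\ep\in D(0,\ep_*)\setminus\cL$. Let $\cE_N$ be the set of $E\in D(E_0,\sigma/160)$ such that $(E,\ep)$ has an $(N,k)$-resonance with $k\in\Lambda_0$. Put $\cE=\limsup\cE_N$.

For all but finitely many $N$ we have $\ep\notin\cL_N$. This implies $(E_*,\ep)\notin\cD_{M'}(k,7N)$ for all $k\in\Lambda_0$. Apply Proposition~\ref{propagate} to $p(\xi)=(E_0+\sigma\xi/10,\ep)$, with $\xi_*=10(E_*-E_0)/\sigma$, with the scales $M'$ and $N=K^jM'$, and with each multiple $k$ of $N$ in $\Lambda_0$. We get
$$\cH^\alpha(\cE_N)\le40K\cdot\frac{20}\alpha\,2^{-\alpha2^j}=O_{\alpha,K}(K^{-2j}).$$
By \eqref{sumj}, $\cE$ has dimension zero.
\end{proof}

\section{Green's function estimates and the proofs of the theorems}\label{loc}

\subsection{Green's function estimates}

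A \emph{generalized eigenfunction} of $h(x)$ with energy $E$ is a nonzero, polynomially bounded solution of $h(x)\psi=E\psi$. By Sch'nol's theorem, one exists for spectrally almost every $E$.\footnote{This does not require $W$ to be invertible. Let $\mu_{nm}$ be the $l\times l$ blocks of the spectral resolution and $\mu=\sum_n(1+n^2)^{-1}\tr\mu_{nn}$. For $\mu$-almost every $E$, the densities $\Phi_{nm}=d\mu_{nm}/d\mu$ are not all zero, satisfy $\norm{\Phi_{nm}}^2\le(1+n^2)(1+m^2)$, and solve the eigenvalue equation in $n$.} So Anderson localization follows if all generalized eigenfunctions with energy in the spectrum decay exponentially.

Cover $\Sigma_F$ by finitely many of the discs $D(E_0,\sigma/160)$, each with its own $K$ and $\ep_*$. The spectrum of $h(x)$ lies within $C/|\la|$ of $\Sigma_F$. Choose $\la_0$ so that for $|\la|>\la_0$ the spectrum is covered by these discs, and $|\ep|=1/|\la|$ is smaller than every $\ep_*$. This $\la_0$ depends only on $W,R,F$.

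It suffices to treat one disc at a time. So we fix $|\la|>\la_0$ and consider real energies $E\in D(E_0,\sigma/160)$. Put
$$\theta=e^{2K}|\ep|\le e^{-4K}.$$

\begin{lemma}\label{green}
Let $\psi$ be a generalized eigenfunction of $h(x)$ with energy $E$. Singularity refers to $p=(E,\ep)$.
\begin{enumerate}[(i)]
\item If $x+n\om$ is not $N$-singular, then $\norm{\psi_n}\le\theta^{|n-n'|}\norm{\psi_{n'}}$ for some $n'$ with $N\le|n-n'|\le10N$.
\item If $\psi_0\ne0$, then $x$ is $N$-singular for all but finitely many $N$.
\item Suppose that whenever $|n|$ is large enough, there is a scale $N\le|n|$ at which $x+n\om$ is not singular. Then
$$\limsup_{|n|\to\infty}\frac1{|n|}\log\norm{\psi_n}\le\log\theta=-\log|\la|+2K .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There is an interval $J=[a,b]$ with $[n-N,n+N]\subset J\subset[n-9N,n+9N]$ and $|f_J(x)|>e^{-KN}$. By Cramer's rule and Proposition~\ref{schwarz}(i), the Green's function $G=(h_J(x)-E)^{-1}$ satisfies
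$$\norm{G(n,m)}\le C^{19N}e^{KN}|\ep|^{|n-m|}.$$
The eigenvalue equation gives
$$\psi_n=\ep\,G(n,a)\,W_a^*\,\psi_{a-1}+\ep\,G(n,b)\,W_{b+1}\,\psi_{b+1}.$$
Hence $\norm{\psi_n}\le e^{2KN}|\ep|^{|n-n'|}\norm{\psi_{n'}}$ for $n'=a-1$ or $n'=b+1$.

(ii) This follows from (i) with $n=0$ and the polynomial bound.

(iii) Fix $0<\delta<1$ and let $|n|$ be large. Starting at $n$, iterate (i) until the total length of the jumps first reaches $(1-\delta)|n|$. Every site $m$ from which we jump satisfies $\delta|n|\le|m|\le2|n|$, so the hypothesis applies to it. The final site has modulus at most $22|n|$. Thus
$$\norm{\psi_n}\le\theta^{(1-\delta)|n|}\max_{|m|\le22|n|}\norm{\psi_m}.$$
Let $|n|\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Localization at a fixed frequency}

\begin{proof}[Proof of Theorem~\ref{thm1} and Theorem~\ref{thm2}(b)]
Let $\om$ be $\cT_F$-Brjuno, and let $\cL$ be given by Proposition~\ref{elim}. We exclude the couplings with $1/\la\in\cL$. They form a set of dimension zero, which is empty if $F$ is non-degenerate. For any other $\la$, let $\cE$ be the corresponding set of energies.

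Let $\cX(N_0)$ be the set of $x\in\T$ for which there is $E\in\cE$ such that $x$ is $N$-singular for $(E,\ep)$ at all scales $N\ge N_0$. We claim that $\cX(N_0)$ has dimension zero.

Given $0<\alpha\le1$, cover $\cE$ by discs $D(E_i,s_i)$ with $E_i\in\cE$ and with $\sum_is_i^{\alpha/(2K^2)}$ as small as we wish. Let $N_i$ be the largest scale with $s_i\le e^{-2KN_i}$. Then $e^{-N_i}\le s_i^{1/(2K^2)}$, so we may assume that all $N_i$ are large and exceed $N_0$.

If $x\in\cX(N_0)$ with $E\in D(E_i,s_i)$, then by \eqref{basic} the phase $x$ satisfies \eqref{weak} at scale $N_i$ for the parameter $(E_i,\ep)$. By Proposition~\ref{near}, and since $\kappa\ge2$,
$$\cH^\alpha(\cX(N_0))\le\sum_i99dN_i^2e^{-\alpha\kappa N_i}=O_\alpha\Bigl(\sum_is_i^{\alpha/(2K^2)}\Bigr).$$
This proves the claim. Hence $\cX=\bigcup_{N_0}\cX(N_0)+\om\Z$ has dimension zero.

Let $x\notin\cX$, and let $\psi$ be a generalized eigenfunction of $h(x)$ with energy $E$. As $\cX$ is invariant under translation by $\om$, we may assume that $\psi_0\ne0$. By Lemma~\ref{green}(ii), $x$ is $N$-singular for all but finitely many $N$. It follows that $E\notin\cE$.

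For large $|n|$, choose a scale $N$ with $20N\le|n|\le20KN$. By Proposition~\ref{elim}, $x+n\om$ is not $N$-singular. Lemma~\ref{green}(iii) shows that $\psi$ decays exponentially.
\end{proof}

\subsection{Localization at a fixed phase}

We use quantifier elimination and cylindrical decomposition in the following form; see \cite[Chapters 5, 11 and 14]{BPR}. Say that a set has \emph{complexity at most $P$}, where $P\ge2$, if it is defined by a first order formula over $\R$ with at most $P$ polynomials of degree at most $P$. The number of variables will be bounded by an absolute constant.

A subset of $\R$ of complexity at most $P$ is a union of at most $P^C$ points and intervals. A subset of $[0,1]^2$ of complexity at most $P$ is a union of at most $P^C$ cells. Each cell lies over a point or an open interval, and it is either a graph or the band between two graphs. These are graphs of continuous semi-algebraic functions, of complexity at most $P^C$. Such a function is differentiable off a finite set.

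\begin{proof}[Proof of Theorem~\ref{thm2}(a)]
Fix $x\in[0,1]$ and let $\om$ vary in $[0,1]$. Frequencies which are not Brjuno are rational or Liouville. They form a set of dimension zero and may be ignored.

\emph{Step 1: the energies.} Let $\om$ be Brjuno and let $\psi$ be a generalized eigenfunction of $h(x)$ with energy $E$. We show that for all but finitely many $N$ there is an interval $I\subset[-N^2,N^2]$ with
\begin{equation}\label{appr}
\dist(E,\spec h_I(x))\le e^{-3KN}.
\end{equation}
By Lemma~\ref{along} on $[N,N^2]$, some $n_+$ in this interval has $\nu(n_+)=0$ and $X(n_+)\le176dN$. Then $|g_N(x+n_+\om)|\ge e^{-CN}$, so $x+n_+\om$ is not $N$-singular. In the same way we find $n_-\in[-N^2,-N]$.

By Lemma~\ref{green}(i), $\norm{\psi_{n_\pm}}$ is at most $e^{-4KN}$ times a polynomial in $N$. For $I=(n_-,n_+)$, a bound of the same kind holds for $\norm{(h_I(x)-E)\psi|_I}$, while $\norm{\psi|_I}$ stays away from zero. Since $h_I(x)$ is Hermitian, \eqref{appr} follows.

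\emph{Step 2: a semi-algebraic set.} For large $N$ we approximate $W,R,F$ on $[-2N^2,2N^2]$ by matrix polynomials of degree at most $N^4$. To do so we truncate their Fourier series at order $CKN$, and then the Taylor series of the exponentials. This gives Hermitian matrices $\tilde h_I(x',\om)$, polynomial in $(x',\om)$, with
$$\norm{\tilde h_I(x',\om)-h_I(x')}\le e^{-3KN}\quad\text{for }x',\om\in[0,1],\ I\subset[-N^2,N^2].$$
Put $\tilde f_I(x',\om,E')=\det[\tilde h_I(x',\om)-E']$. Let $S_N$ be the set of $(\om,x')\in[0,1]^2$ for which there is a real $E'$ with $|E'-E_0|\le\sigma/2$ such that
\begin{gather*}
\tilde f_I(x,\om,E')=0\quad\text{for some interval }I\subset[-N^2,N^2],\\
|\tilde f_{[-5N,5N]+n}(x',\om,E')|\le2e^{-KN}\quad\text{for all }|n|\le4N .
\end{gather*}
Let $S_N'$ be the union of those vertical fibers of $S_N$ which contain no interval of length $e^{-N}$. It has complexity at most $N^C$.

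Changing the matrices by at most $3e^{-3KN}$ in norm changes the determinants in the second condition by less than $e^{-KN}$. This has two consequences for a Brjuno $\om$ and large $N$.

First, each $x'$ in the fiber of $S_N$ over $\om$ satisfies \eqref{weak} for one of at most $N^7$ energies $E'$. By Proposition~\ref{near} this fiber has measure less than $e^{-N}$, so it lies in $S_N'$. Second, for $E$ as in Step 1, \eqref{appr} now shows that for every $k\in\Z$,
\begin{equation}\label{inS}
x+k\om\text{ is $N$-singular for }(E,\ep)\ \Longrightarrow\ (\om,\{x+k\om\})\in S_N',
\end{equation}
where $\{\cdot\}$ is the fractional part.

\emph{Step 3: the frequencies.} For $L$ a large power of $2$, let $N$ be the smallest scale with $N\ge(\log L)^2$. Then $N\le K(\log L)^2\le L$. Put
$$\Omega_L=\bigl\{\om\colon(\om,\{x+k\om\})\in S_N'\text{ for some }L\le|k|\le2L\bigr\}.$$
Decompose $S_N'$ into at most $N^C$ cells. Those lying over points contribute finitely many frequencies. Any other cell lies over an interval $\Delta$, and it is contained in
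$$\{(\om,x')\colon\om\in\Delta,\ 0\le x'-\tau(\om)\le e^{-N}\},$$
where $\tau\colon\Delta\to[0,1]$ is its lower boundary.

The set where $\tau'$ exists, and the set where in addition $|\tau'|\le L/2$, have complexity at most $N^C$. So up to finitely many points, $\Delta$ splits into at most $N^C$ open intervals, on each of which either $|\tau'|>L/2$ or $|\tau'|\le L/2$.

By the mean value theorem, an interval of the first kind has length at most $2/L$. On an interval of the second kind, fix integers $k,i$ with $L\le|k|\le2L$ and $|i|\le2L+1$. The function $x+k\om-i-\tau(\om)$ has derivative at least $L/2$ in modulus. So it takes values in $[0,e^{-N}]$ on a set of diameter at most $e^{-N}$. Altogether,
$$\cH^\alpha(\Omega_L)\le N^C\bigl(L^{-\alpha}+L^2e^{-\alpha N}\bigr).$$
This is summable over the powers of $2$ for every $\alpha$. Hence $\Omega=\limsup\Omega_L$ has dimension zero.

Finally, let $\om\notin\Omega$ be Brjuno and let $\psi$ be as in Step 1. For large $|n|$, choose $L$ with $L\le|n|\le2L$, and let $N\le|n|$ be the corresponding scale. By \eqref{inS}, $x+n\om$ is not $N$-singular. Lemma~\ref{green}(iii) shows that $\psi$ decays exponentially.
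\end{proof}

\end{document}
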